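\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ma}{\widetilde{\alpha}}
\newcommand{\dv}{\operatorname{div}}

\title{Uniform estimates for oscillatory integrals\\ with nonsingular principal part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The sharp rate of decay, uniform under all small smooth perturbations, is obtained for oscillatory integrals in $n$ variables whose phase has a weighted homogeneous principal part with an isolated complex critical point. For cubic phases this weakens Gressman's nondegeneracy hypothesis to a generic condition at one point, and extends his generic estimate from $n \geq 18$ to every $n$. For an arbitrary smooth phase, every rate below the minimal exponent is shown to be uniform. The key step is to regard a high moment of the integral, taken over the perturbations, as a single oscillatory integral.
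\end{abstract}

The subject of this paper is the size, for large $\lambda$, of
\begin{equation}
I(\lambda,\xi) := \int e^{i\lambda(\Phi(x)+\xi\cdot x)}\psi(x)\,dx \label{osc}
\end{equation}
(here $x \in \R^n$, $\Phi$ is smooth and real, and $\psi$ is smooth and compactly supported). Bounds which are uniform in $\xi$ express the Fourier decay of measures on the graph of $\Phi$. A stronger kind of uniformity will be considered here. Say that $\Phi$ has {\it stable decay of order $\alpha$ at $x_0$} if every neighborhood $\Omega$ of $x_0$ contains a neighborhood $U$ for which there are $N$, $\epsilon>0$, and $C$ with
\begin{equation}
\left|\int e^{i\lambda\Psi(x)}\psi(x)\,dx\right| \leq C|\lambda|^{-\alpha}\|\psi\|_{C^N} \label{stable}
\end{equation}
for all real $\lambda \neq 0$, all $\psi\in C_c^\infty(U)$, and all smooth real $\Psi$ such that $\|\Psi-\Phi\|_{C^N(\Omega)}\leq\epsilon$.

Arnold \cite{arnold} conjectured that the decay rate of an individual phase persists under perturbation. Duistermaat \cite{duistermaat} and Colin de Verdi\`ere \cite{cdv} confirmed this for the simple and parabolic singularities, and Karpushkin \cite{karp1}, \cite{karp2} for the hyperbolic singularities and for analytic phases in two variables. Ikromov and M\"uller \cite{im} treated linear perturbations of smooth phases of finite type in two variables. In three variables the conjecture is false, as Varchenko \cite{varchenko} showed. In high dimensions Greenblatt \cite{greenblatt} has estimates for linear perturbations of weighted homogeneous phases, which are in general not sharp.

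The closest earlier work is that of Gressman \cite{gressman}, who proved two sharp estimates for \eqref{osc}. Let $H_x$ be the Hessian of $\Phi$ at $x$, and let $V_{\mu,x}$ be the span of its eigenvectors with eigenvalues of modulus at most $\mu$. His first theorem assumes that there are positive $K'$, $M$, $R$ such that, for every $x\in\Omega$, every $\mu\leq M$, and every unit $v\in V_{\mu,x}$, some unit $v'\in V_{R\mu,x}$ satisfies
\begin{equation}
(v\cdot\nabla)^2(v'\cdot\nabla)\Phi\geq K' \quad\mbox{on }\Omega. \label{gcond}
\end{equation}
The conclusion is locally the bound $|\lambda|^{-\frac{n-k}{2}-\frac k3}$ for small $\xi$, where $k=\dim V_{M,x}$. His second theorem gives $|\lambda|^{-n/3}$ for phases which agree to third order with a generic cubic form, provided that $n\geq18$.

Both results turn out to be cases of one theorem. Call a real polynomial {\it nonsingular} if it has no {\it complex} critical point other than the origin.
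\begin{theorem}\label{cubicthm}
Suppose that $V:=\ker H_{x_0}$ has dimension $k$ and that the cubic form $v\mapsto(v\cdot\nabla)^3\Phi(x_0)$ on $V$ is nonsingular. Then there are a neighborhood $U$ of $x_0$ and constants $N$, $\epsilon>0$, $C$ such that
\[ \left|\int e^{i\lambda(\Psi(x)+\xi\cdot x)}\psi(x)\,dx\right|\leq C|\lambda|^{-\frac{n-k}{2}-\frac k3}\|\psi\|_{C^N} \]
for all $\lambda \neq 0$, all $\xi\in\R^n$, all $\psi\in C_c^\infty(U)$, and all smooth real $\Psi$ within $\epsilon$ of $\Phi$ in $C^N$. The exponent is optimal for every such $\Phi$.
\end{theorem}
The hypothesis holds exactly when a discriminant is nonzero, so it is explicit and generic for every $n$ and $k$. It is also implied by \eqref{gcond}; see proposition \ref{compare}. (The one respect in which \cite{gressman} remains stronger is that it needs only $n+1$ derivatives of the phase, whereas $N$ is not computed here.)

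The degree three plays no special role. Fix rational weights $w_1,\ldots,w_n$ in $(0,\frac12]$, and put $|w|:=\sum w_i$ and $\delta_rx:=(r^{w_1}x_1,\ldots,r^{w_n}x_n)$. The weight of a monomial $x^\beta$ is $w\cdot\beta$.
\begin{theorem}\label{sharpthm}
Let $p$ be a nonsingular real polynomial with $p(\delta_rx)=rp(x)$, and suppose that the Taylor series of $\Phi-p$ at the origin contains only monomials of weight greater than one. Then $\Phi$ has stable decay of order $|w|$ at the origin. Moreover, if $\psi(0)\neq0$, then for every $\epsilon>0$
\begin{equation}
\liminf_{\lambda\to\infty}\ \lambda^{|w|}\sup_{|\xi|\leq\epsilon}|I(\lambda,\xi)|>0. \label{lower}
\end{equation}
\end{theorem}
\begin{corollary}\label{disp}
If $P$ is a real polynomial of degree $m\geq2$ whose leading form $p$ is nonsingular, then
$\|e^{itP(-i\nabla)}\|_{L^1(\R^n)\to L^\infty(\R^n)}\leq C|t|^{-n/m}$ for all $t\neq0$, with $C$ depending only on $p$.
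\end{corollary}

Behind these results is an estimate which requires no nondegeneracy at all. It is stated in terms of Saito's minimal exponent $\ma_y(f)$ of a polynomial $f$ at a point $y$, whose definition is recalled in section \ref{minsec}. For smooth $\Phi$, let $\ma_y(\Phi)$ be the upper limit, as $M\to\infty$, of the minimal exponents at $y$ of its Taylor polynomials of degree $M$ at $y$. At a critical point of finite multiplicity this sequence is eventually constant, and its value is, up to sign, the complex oscillation index of \cite{agv}.
\begin{theorem}\label{genthm}
A smooth real phase $\Phi$ has stable decay of order $\alpha$ at $x_0$ whenever $0<\alpha<\ma_{x_0}(\Phi)$.
\end{theorem}
Thus Arnold's conjecture becomes true in every dimension, up to an arbitrarily small loss in the exponent, once the real oscillation index is replaced by the complex one. Related stability theorems for integrals of $|f|^{-c}$ are due to Phong and Sturm \cite{ps} and to Demailly and Koll\'ar \cite{dk}. For exponential sums, uniform bounds in terms of the minimal exponent are conjectured by Cluckers and Nguyen \cite{cn}; see Nguyen and Yasuda \cite{ny} for recent progress on weighted homogeneous polynomials.

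{\bf Examples.} For $n\geq3$ the cubic $x_2^2x_3-x_1^3-x_1x_3^2+\sum_{j\geq4}x_j^3$ is nonsingular, so theorem \ref{cubicthm} applies at the origin. Condition \eqref{gcond} fails in every neighborhood of the origin, because at $(t,0,0,t,\ldots,t)$ the kernel of the Hessian is the $x_2$-axis, on which the cubic vanishes. Next, it is not enough to exclude real critical points. The form $-x_1^3+x_1(x_2^2+x_3^2+x_4^2)$ has none away from the origin, yet arbitrarily small linear perturbations reduce its decay to $\lambda^{-1}$ \cite{gressman}. Finally, the endpoint cannot be included in theorem \ref{genthm}: the phase $x_1^2x_2^2$ has minimal exponent $\frac12$ and decay $\lambda^{-1/2}\log\lambda$.

The proofs run as follows. Section \ref{minsec} collects the known properties of minimal exponents. In section \ref{momentsec} the $2q$-th moment of the integral over a space of polynomial phases is written as one oscillatory integral, whose minimal exponent is at least $2q$ times the original one. Letting $q$ grow gives theorem \ref{genthm}. Section \ref{gapsec} shows that a nontrivial deformation of $p$ of lower weight has minimal exponent {\it strictly} greater than $|w|$ everywhere. This surplus absorbs the loss in theorem \ref{genthm}, and a rescaling argument in the manner of \cite{duistermaat} and \cite{cdv} then yields theorem \ref{sharpthm} in section \ref{sharpsec}. Theorem \ref{cubicthm} and the comparison with \eqref{gcond} occupy section \ref{cubicsec}.

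\section{Minimal exponents}\label{minsec}
Throughout, $A\lesssim B$ means $A\leq CB$ with $C$ independent of $\lambda$ and of the perturbation. In proving \eqref{stable} one may assume that $\lambda$ is large and positive. The ideal generated by the first partial derivatives of a polynomial $f$ is denoted by $J_f$.

Let $f$ be a nonconstant complex polynomial with $f(y)=0$. Its Bernstein--Sato polynomial at $y$ is the monic polynomial $b$ of least degree for which
\begin{equation}
b(s)f^s=L(s)f^{s+1}, \label{bs}
\end{equation}
where $L(s)$ is a polynomial in $s$ whose coefficients are differential operators regular near $y$. One has $b(s)=(s+1)\tilde b(s)$, and the roots of $\tilde b$ are negative rational numbers. The minimal exponent $\ma_y(f)$ is the negative of the largest root of $\tilde b$; it is $\infty$ if $y$ is not a critical point. In general one sets $\ma_y(f):=\ma_y(f-f(y))$, and constants are assigned the exponent zero. The following published results will be used.
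\begin{enumerate}
\item[(M1)] If $Y$ is an affine subspace through $y$, then $\ma_y(f)\geq\ma_y(f|_Y)$ \cite[Theorem E(1)]{mp}.
\item[(M2)] On nonconstant polynomials of bounded degree, $\ma_y(f)$ is a lower semicontinuous function of $(y,f)$ \cite[Theorem E(2)]{mp}. For isolated critical points this goes back to Steenbrink \cite{st85}.
\item[(M3)] The minimal exponent of $f_1(x_1)+f_2(x_2)$ at $(y_1,y_2)$ is $\ma_{y_1}(f_1)+\ma_{y_2}(f_2)$ \cite{saito}.
\item[(M4)] For $p$ as in theorem \ref{sharpthm}, $\ma_0(p)=|w|$ \cite[Section 1.5]{jksy}.
\item[(M5)] Let $n\geq2$, and let $y$ be an isolated critical point with $f(y)=0$. For a continuous family $\gamma(t)$ of cycles in the Milnor fibers at $y$, the period $\int_{\gamma(t)}dx/df$ is a convergent sum of terms $c\,t^{\beta-1}(\log t)^j$ with $\beta\geq\ma_y(f)$. For some $\gamma$ the exponent $\beta=\ma_y(f)$ occurs.
\end{enumerate}
For the expansion in (M5) see \cite{malgrange} or \cite{agv}. That the least exponent is attained by the form $dx$ itself follows from \cite[4.11]{ds} or \cite[Proposition 1.4]{jksy}: the filtration of the local Jacobian ring by order of vanishing of periods consists of ideals, so its first proper step does not contain $1$.

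The link with real integrals is classical (compare Malgrange \cite{malgrange}). A proof is included because the critical points below are not isolated.
\begin{proposition}\label{single}
Let $f$ be a real polynomial and let $\chi\in C_c^\infty$. If $\ma_y(f)>\beta>0$ at every point of the support of $\chi$, then $\int e^{i\lambda f}\chi=O(\lambda^{-\beta})$.
\end{proposition}
\begin{proof}
By a partition of unity, it suffices to consider amplitudes supported in a small neighborhood of a critical point $y$, with $f(y)=0$. Each $I_\chi(\lambda):=\int e^{i\lambda f}\chi$ then has an asymptotic expansion in terms $\lambda^{-\gamma}(\log\lambda)^j$, where $j$ is bounded and $\gamma$ lies in a discrete set of positive numbers independent of $\chi$ \cite[Theorem 6.3]{agv}. Let $\vartheta:=\lambda\,\partial_\lambda$. Since $\vartheta I_\chi=i\lambda I_{f\chi}$ has such an expansion too, the expansions may be differentiated term by term.

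Taking $s=j\geq0$ in \eqref{bs} gives $\tilde b(j)f^j/j!=L(j)f^{j+1}/(j+1)!$, and taking $s=-1$ gives $L(-1)1=0$. Multiply by $(i\lambda)^j$ and sum to obtain
\[ \tilde b(\vartheta)e^{i\lambda f}=(i\lambda)^{-1}L(\vartheta-1)e^{i\lambda f}. \]
After integration by parts, $\tilde b(\vartheta)I_\chi=\lambda^{-1}\sum_l\vartheta^lI_{\chi_l}$ for finitely many amplitudes $\chi_l$ supported in the same neighborhood. Let $\gamma$ be the least exponent which occurs for any amplitude (if none occurs there is nothing to prove), and choose $\chi$ for which it occurs. The right-hand side has no term with exponent $\gamma$. Inspection of the highest power of the logarithm on the left shows that $\tilde b(-\gamma)=0$. Hence $\gamma\geq\ma_y(f)>\beta$.
\end{proof}

\section{Moment construction}\label{momentsec}
The constant in proposition \ref{single} depends on $f$ in an uncontrolled way. This dependence is removed by making the coefficients of the phase into variables of integration. Passing from high moments to pointwise bounds is a familiar device for exponential sums, and the improvement of singularities under repeated convolution has been exploited by Glazer and Hendel \cite{gh}. The point here is that (M1) and (M3) make the moment estimate lossless. Let ${\mathcal P}_M$ be the space of real polynomials on $\R^n$ of degree at most $M$.
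\begin{proposition}\label{moment}
Let $T\in{\mathcal P}_M$ and $0<\alpha_1<\ma_0(T)$. There are a function $\chi\in C_c^\infty(\R^n)$, equal to one near the origin, and a ball $W\subset{\mathcal P}_M$ centered at $T$, such that
\[ \sup_{P\in W}\left|\int e^{i\lambda P(x)}\chi(x)\,dx\right|\lesssim\lambda^{-\alpha_1}. \]
\end{proposition}
\begin{proof}
Fix $\alpha_2$ with $\alpha_1<\alpha_2<\ma_0(T)$. By (M2), $\ma_x(P)>\alpha_2$ for all $(x,P)$ in a neighborhood $U_0\times W_0$ of $(0,T)$. Choose a real $\chi\in C_c^\infty(U_0)$ equal to one near the origin. Choose a nonnegative $\rho\in C_c^\infty(W_0)$ equal to one on the double of a ball $W$ centered at $T$. Call the integral in the statement $K(\lambda,P)$. For every positive integer $q$,
\[ \int|K(\lambda,P)|^{2q}\rho(P)\,dP=\int e^{i\lambda f}\,\chi(x_1)\cdots\chi(x_{2q})\rho(P)\,dx_1\cdots dx_{2q}\,dP, \]
where
\[ f(x_1,\ldots,x_{2q},P):=\sum_{j=1}^{2q}(-1)^jP(x_j). \]
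This is a single real polynomial in the $x_j$ and the coefficients of $P$. Consider any point in the support of the amplitude. By (M3), the restriction of $f$ to the subspace through that point on which $P$ is fixed has minimal exponent greater than $2q\alpha_2$. By (M1), so does $f$. Proposition \ref{single} now gives
\begin{equation}
\int|K(\lambda,P)|^{2q}\rho(P)\,dP\leq C_q\lambda^{-2q\alpha_2}. \label{momentbd}
\end{equation}

Let $m:=\dim{\mathcal P}_M$, let $P_0\in W$, and put $A:=|K(\lambda,P_0)|$, so that $A\lesssim1$. Since $|\nabla_PK|\lesssim\lambda$, one has $|K|\geq A/2$ and $\rho=1$ on a ball of radius $cA/\lambda$ about $P_0$. Therefore \eqref{momentbd} implies $A^{2q+m}\lambda^{-m}\leq C_q'\lambda^{-2q\alpha_2}$. It remains to fix $q$ so large that $(2q\alpha_2-m)/(2q+m)\geq\alpha_1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{genthm}]
Take $x_0=0$ and $\alpha<\alpha_1<\ma_0(\Phi)$. Choose $M\geq1$ such that $n/(M+1)\leq\alpha_1-\alpha$ and such that the Taylor polynomial $T$ of $\Phi$ of degree $M$ satisfies $\ma_0(T)>\alpha_1$. Let $\chi$ and $W$ be given by proposition \ref{moment}. Fix $N>\max\{M,n\}$ with $(N-n)M/(M+1)\geq\alpha_1$. If the ball $U$ about the origin and the number $\epsilon$ are small enough, then $\chi=1$ on $2U\subset\Omega$. Moreover, for every $y\in2U$ and every admissible $\Psi$, the Taylor polynomial $P_y$ of $\Psi$ at $y$ of degree $M$ lies in the ball concentric with $W$ of half the radius.

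Put $h:=\lambda^{-1/(M+1)}$ and normalize $\|\psi\|_{C^N}=1$. A smooth partition of unity at scale $h$ splits $\psi$ into $O(h^{-n})$ pieces $\psi_y$, each supported in $2U$ within $O(h)$ of a point $y\in2U$. Set
\[ a_y:=\psi_y\,e^{i\lambda(\Psi-P_y)}. \]
On the support of $\psi_y$, Taylor's theorem gives $|\lambda\partial^\beta(\Psi-P_y)|\lesssim h^{-|\beta|}$ for $|\beta|\leq N$. Hence $|\partial^\beta a_y|\lesssim h^{-|\beta|}$, and $|\widehat{a_y}(\eta)|\lesssim h^n(1+h|\eta|)^{-N}$. Because $a_y=\chi a_y$, Fourier inversion yields
\[ \int e^{i\lambda\Psi}\psi_y\,dx=(2\pi)^{-n}\int\widehat{a_y}(\eta)\int e^{i\lambda(P_y(x)+\lambda^{-1}\eta\cdot x)}\chi(x)\,dx\,d\eta. \]
When $|\eta|\leq c\lambda$ the inner phase belongs to $W$, so these frequencies contribute $O(\lambda^{-\alpha_1})$. The others contribute $O((h\lambda)^{n-N})=O(\lambda^{-\alpha_1})$. Summing over the pieces gives $O(h^{-n}\lambda^{-\alpha_1})=O(\lambda^{-\alpha})$.
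\end{proof}

\section{Deformations of lower weight}\label{gapsec}
Let $p$ be as in theorem \ref{sharpthm}, and for any function $g$ write $g_r:=r^{-1}g\circ\delta_r$. Choose monomials whose classes form a basis of $\C[x]/J_p$. Let $\varphi_1,\ldots,\varphi_\nu$ be those of weight strictly between zero and one, and let ${\mathcal S}$ be their real span. The goal of this section is the following strict inequality.
\begin{proposition}\label{gap}
If $g\in{\mathcal S}$ is nonzero, then $\ma_y(p+g)>|w|$ for every $y$.
\end{proposition}
The weak inequality is immediate. Indeed $\ma_y(p+g)=\ma_{\delta_{1/r}y}(p+g_r)$, and both $g_r$ and $\delta_{1/r}y$ tend to zero as $r\to\infty$, so (M2) and (M4) apply. Equality will be excluded by means of Griffiths' positivity of the top Hodge bundle \cite{griffiths70}. The relation between that bundle and minimal exponents, for hypersurfaces of Calabi--Yau type, has been studied by Park \cite{park1}, \cite{park2}.

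Some normalization is needed first. Write $w_i=a_i/D$ with integers $a_i\geq2$, so that $D\geq4$, and give $x_i$ the degree $a_i$. Adjoin one or more variables $z_j$ of degree one and add $\sum z_j^D$ to $p$. By (M3), this raises $|w|$ and the minimal exponent at $(y,0)$ by the same amount. The number of new variables can be chosen so that, with the letters $x$, $n$, $p$, $w$ now referring to the enlarged system,
\[ 1+\sum_{i=1}^na_i=\ell D,\qquad\mbox{that is,}\qquad|w|=\ell-\frac1D, \]
for a positive integer $\ell$. Define
\begin{equation}
\sigma:=\sum_{i=1}^n(D-2a_i)=2\left[\left(\frac n2-\ell\right)D+1\right]. \label{socle}
\end{equation}
Since $\sigma\geq D-2\geq2$, it follows that $\ell\leq n/2$.

Let ${\mathcal L}$ be the set of complex polynomials $f$ for which $f-p$ has degree less than $D$. Introduce one more variable $x_0$ of degree $a_0=1$ and put $X:=(x_0,x)$. Let $F$ be the homogeneous polynomial of degree $D$ with $F(1,x)=f(x)$, and let $F_t:=F-tx_0^D$. By Euler's identity, $F_t$ has no critical point other than the origin exactly when $t$ is not a critical value of $f$.

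The polynomials $x_0,\partial_1F,\ldots,\partial_nF$ have only the origin as a common zero, so they form a regular sequence in any order. In particular $x_0$ is not a zero divisor modulo $(\partial_1F,\ldots,\partial_nF)$, and consequently the top-degree part of any element of $J_f$ lies in $J_p$. Also, $f$ has finitely many critical points, and they vary continuously with $f$. Call $f$ {\it simple} if its critical points are nondegenerate and have distinct critical values. Simple polynomials are dense in ${\mathcal L}$, as one sees by adding a generic linear function.

\begin{proposition}\label{nonexact}
If $f\in{\mathcal L}$ is simple and has $0$ as a critical value, then the form $dX/F^\ell$ is not exact on $\C^{n+1}\setminus F^{-1}(0)$.
\end{proposition}
\begin{proof}
Suppose that it is. By Grothendieck's algebraic de Rham theorem \cite{groth}, $dX/F^\ell=d(\iota_v\,dX/F^j)$ for some $j\geq\ell$ and some polynomial vector field $v=\sum_{i=0}^nv_i\partial_i$. Take the least $j\geq\ell$ for which this is possible. Passing to a homogeneous component, assume that $\deg v_i=a_i+e$, where $e:=(j-\ell)D$. The equation reads
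\[ F\dv v-j\,v(F)=F^{j+1-\ell}, \]
so $F$ divides $v(F)$. Let $E:=\sum_{i=0}^na_ix_i\partial_i$. If $A$ is homogeneous of degree $e$, then $\dv(AE)=jDA$ and $AE(F)=DAF$, so subtracting $AE$ from $v$ preserves the equation. It may therefore be assumed that
\[ v(F)=0,\qquad\dv v=F^{j-\ell}. \]

Put $h(x):=v_0(1,x)$. The field $v-(v_0/x_0)E$ has no $\partial_0$ component; let $\bar v$ be its restriction to $x_0=1$. Then
\begin{equation}
\bar v(f)=-Dhf,\qquad\dv\bar v+jDh=f^{j-\ell}. \label{affine}
\end{equation}
Let $y_0$ be the critical point with $f(y_0)=0$. The first equation shows that $h$ vanishes at all the other critical points. Its linear terms at $y_0$ give $\bar v(y_0)=0$. Its quadratic terms give $QB+B^tQ=-Dh(y_0)Q$, where $Q$ is the Hessian of $f$ and $B$ is the derivative of $\bar v$ at $y_0$. Multiplying by $Q^{-1}$ and taking traces, $\dv\bar v(y_0)=-\frac n2Dh(y_0)$. The second equation in \eqref{affine} thus becomes
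\begin{equation}
D\left(j-\frac n2\right)h(y_0)=\begin{cases}1&\mbox{if }j=\ell,\\0&\mbox{if }j>\ell.\end{cases} \label{node}
\end{equation}

If $j>n/2$, then $j>\ell$, and \eqref{node} gives $h(y_0)=0$. If $j\leq n/2$, then $\deg h\leq e+1\leq\sigma/2<\sigma$ by \eqref{socle}. The weighted Euler--Jacobi theorem \cite{cds} states that, for polynomials $h$ of degree less than $\sigma$, the sum of $h/\det(\partial_i\partial_{i'}f)$ over the critical points is zero. So again $h(y_0)=0$. In either case \eqref{node} now forces $j>\ell$.

Since $h$ vanishes at every critical point and these are nondegenerate, $h\in J_f$. Homogenizing and cancelling a power of $x_0$, one finds $v_0=\sum_{i\geq1}A_i\partial_iF$. The field $v-\sum_{i\geq1}A_i(\partial_iF\,\partial_0-\partial_0F\,\partial_i)$ is then a relation among the members of the regular sequence $\partial_1F,\ldots,\partial_nF$, so it is a combination of the trivial relations. Altogether $\iota_v\,dX=dF\wedge\beta$ for a polynomial form $\beta$. But then
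\[ \frac{dX}{F^\ell}=-\frac{dF\wedge d\beta}{F^j}=\frac1{j-1}\,d\left(\frac{d\beta}{F^{j-1}}\right), \]
which contradicts the minimality of $j$.
\end{proof}

Two classical results of Hodge theory are required next.
\begin{enumerate}
\item[(H1)] (Griffiths \cite{griffiths69}; for weights, Steenbrink \cite{st77} and Dolgachev \cite[Section 4]{dolgachev}.) Let $G$ range over the homogeneous polynomials of degree $D$ in $X$ with no critical point but the origin. The groups $H^{n+1}(\C^{n+1}\setminus G^{-1}(0),\C)$ are identified, by taking residues, with the primitive middle cohomology of the weighted projective hypersurfaces $G=0$. They form a polarized variation of Hodge structure. Because $\sum_{i=0}^na_i=\ell D$, the smallest nonzero step of the Hodge filtration is the line spanned by $\omega_G:=[dX/G^\ell]$. For $A$ of degree $D$, the class $[A\,dX/G^{\ell+1}]$ belongs to the next step, and it lies in that line if and only if $A\in J_G$.
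\item[(H2)] (Schmid \cite[Section 6]{schmid}.) In a polarized variation of Hodge structure over a punctured disc, the Hodge norm of a multivalued flat section is bounded by a power of $\log(1/|t|)$ as $t\to0$ with bounded argument.
\end{enumerate}
For $f\in{\mathcal L}$ and $t$ not a critical value of $f$, use the Hodge norm to define
\[ u_f(t):=-\log\|\omega_{F_t}\|. \]
This is a continuous function of $(f,t)$. Families of cycles are flat sections of the dual variation. By (H2), therefore, any continuous family of cycles $\Gamma(t)$, defined for $t$ near a critical value $c$ with $0\leq\arg(t-c)\leq2\pi$, satisfies
\begin{equation}
u_f(t)\leq-\log\left|\int_{\Gamma(t)}\frac{dX}{F_t^\ell}\right|+C\log\log\frac1{|t-c|}. \label{period}
\end{equation}
The double logarithm is harmless. A subharmonic function on a punctured disc which is at most $o(\log(1/|t-c|))$ extends subharmonically across $c$, as one sees by adding $\epsilon\log|t-c|$, applying the maximum principle, and letting $\epsilon\to0$.

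\begin{proposition}\label{subharm}
For every $f\in{\mathcal L}$, the function $u_f$ extends to a subharmonic function on $\C$, and $u_f(t)=\frac1D\log|t|+O(1)$ as $t\to\infty$. At a regular value $t$, $\Delta u_f(t)=0$ only if $x_0^D\in J_{F_t}$.
\end{proposition}
\begin{proof}
Write $\omega=\omega_{F_t}$. Its derivative in $t$ is $\omega'=\ell\,[x_0^D\,dX/F_t^{\ell+1}]=a\omega+\eta$, where $\eta$ lies in the next summand of the Hodge decomposition. The polarization gives a flat Hermitian form $\langle\cdot,\cdot\rangle$ for which $\omega$ and $\eta$ are orthogonal, $\langle\omega,\omega\rangle=\|\omega\|^2$, and $\langle\eta,\eta\rangle=-\|\eta\|^2$. Hence
\[ 2\,\partial_t\partial_{\bar t}\,u_f=\frac{|\langle\omega',\omega\rangle|^2-\langle\omega,\omega\rangle\langle\omega',\omega'\rangle}{\|\omega\|^4}=\frac{\|\eta\|^2}{\|\omega\|^2}. \]
This proves subharmonicity away from the critical values and, by (H1), the last assertion.

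For large $t$ choose $\tau$ with $\tau^D=1/t$. The substitution $x_0\mapsto\tau x_0$ turns $F_t$ into $G_\tau:=F(\tau x_0,x)-x_0^D$. It induces an isomorphism of polarized Hodge structures which sends $\omega_{F_t}$ to $\tau\omega_{G_\tau}$. As $\tau\to0$, $G_\tau$ tends to $p-x_0^D$, which has no critical point but the origin. Thus $\|\omega_{F_t}\|$ is comparable to $|t|^{-1/D}$.

It remains to show that $u_f$ is bounded above near each critical value $c$. If $f$ is simple, proposition \ref{nonexact} applied to $f-c$ provides a compact cycle in $\{F_c\neq0\}$ on which $dX/F_c^\ell$ has nonzero integral. The same cycle avoids $\{F_t=0\}$ for $t$ near $c$, and the integral is continuous in $t$. So \eqref{period} shows that $u_f$ extends across $c$. For general $f$, take simple $f_j\to f$ and a small circle about $c$ which neither meets nor encloses another critical value of $f$. On this circle $u_{f_j}\to u_f$ uniformly, and inside it the convergence is pointwise except at $c$. The maximum principle for $u_{f_j}$ therefore bounds $u_f$ inside the circle.
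\end{proof}

\begin{proof}[Proof of proposition \ref{gap}]
Let $f:=p+g$ with $g=\sum s_j\varphi_j \neq 0$, and suppose that $\ma_y(f)=|w|=\ell-1/D$. Put $c:=f(y)$ and take the cycles $\gamma(t)\subset\{f=t\}$ furnished by (M5) for $f-c$. Let $\gamma'(t)\subset\{f\neq t\}$ be the tube around $\gamma(t)$, and let $\Gamma(t)$ be swept out from $\{1\}\times\gamma'(t)$ by the circle action $x_i\mapsto e^{\sqrt{-1}\,a_i\theta}x_i$, $0\leq i\leq n$. In the coordinates $x_0$ and $x_i/x_0^{a_i}$, the form $dX/F_t^\ell$ is the product of $dx_0/x_0$ and $dx/(f-t)^\ell$. By Leray's residue formula,
\[ \int_{\Gamma(t)}\frac{dX}{F_t^\ell}=\pm\frac{(2\pi i)^2}{(\ell-1)!}\,\frac{d^{\ell-1}}{dt^{\ell-1}}\int_{\gamma(t)}\frac{dx}{df}. \]
The leading exponent $\ell-1-1/D$ of the last integral is not an integer, so its term survives the differentiation. The left-hand side therefore has modulus at least a constant times $|t-c|^{-1/D}$ near $c$.

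By \eqref{period} and proposition \ref{subharm}, the function $u_f(t)-\frac1D\log|t-c|$ extends subharmonically across $c$, and it is bounded near infinity. A subharmonic function on $\C$ which is bounded above is constant. Consequently, at any regular value $t$,
\[ x_0^D=\sum_{i=0}^nv_i\,\partial_iF_t \]
with $v_0$ homogeneous of degree one. Now set the auxiliary variables $z_j$ equal to zero. The original variables have degree at least two, so $v_0$ becomes $\kappa x_0$ for a constant $\kappa$. Setting $x_0=1$ shows that
\[ 1+\kappa Dt-\kappa\sum_j(D-\deg\varphi_j)s_j\varphi_j \]
belongs to the Jacobian ideal of the original polynomial $p+g$. If this expression were nonzero, its top-degree part would lie in $J_p$, contrary to the choice of the $\varphi_j$. So it is zero. As some $s_j$ is nonzero, $\kappa=0$, and then $1=0$. This contradiction completes the proof.
\end{proof}

\section{Proof of theorem 2}\label{sharpsec}
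Return to the original variables, and let $B_r$ be the ball of radius $r$ about the origin. Let $N>1/\min w_i$. If the Taylor series of $R$ at the origin has no monomials of weight less than one, then
\begin{equation}
\|R_r\|_{C^N(B_2)}\lesssim\|R\|_{C^N(B_2)}\qquad(0<r\leq1). \label{rescale}
\end{equation}
Indeed, each Taylor coefficient of order less than $N$ is multiplied by $r^{w\cdot\beta-1}\leq1$, and the rescaled remainder has norm $O(r^{N\min w_i-1})$. The same holds on $B_1$. If monomials of weight one are absent too, this reasoning gives $R_r\to0$ in $C^N$ as $r\to0$. In particular $\Phi_r\to p$. After one fixed dilation, it is therefore enough to prove \eqref{stable} with $\alpha=|w|$ for $\psi$ supported in $B_{1/8}$ and $\Psi$ close to $p$ in $C^N(B_2)$. Normalize $\|\psi\|_{C^N}=1$.

The first step is a change of variables which puts the terms of low weight into ${\mathcal S}$. Let ${\mathcal V}$ be the space of real polynomial vector fields $v$ whose $i$-th component contains only monomials of weight less than $w_i$. The span of the nonconstant monomials of weight less than one is ${\mathcal S}\oplus{\mathcal J}$, where ${\mathcal J}:=\{v\cdot\nabla p: v\in{\mathcal V}\}$. Let $\Theta(v,\Psi)$ be the ${\mathcal J}$-component of the corresponding part of the Taylor series of $\Psi(x+v(x))$ at the origin. It involves only derivatives of $\Psi$ of order less than $N$ at $v(0)$, so it is a $C^1$ function of $(v,\Psi)$ near $(0,p)$ in ${\mathcal V}\times C^N$. Moreover $\Theta(0,p)=0$, and the derivative in $v$ at that point is the surjection $v\mapsto v\cdot\nabla p$. The implicit function theorem gives a solution $v$ of $\Theta(v,\Psi)=0$ which tends to zero as $\Psi\to p$.

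When the variables are ordered by weight, $x\mapsto x+v(x)$ is triangular, so it is a diffeomorphism with Jacobian one. After this substitution, and after discarding a constant, it may be assumed that $\psi$ is supported in $B_{1/2}$ and that
\[ \Psi=p+g+R. \]
Here $g\in{\mathcal S}$, the Taylor series of $R$ has no monomials of weight less than one, and $g$ and $\|R\|_{C^N(B_1)}$ are as small as desired.

Fix $\chi\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$, and let $\zeta:=\chi-\chi\circ\delta_2$, which vanishes near the origin. Let $\|\cdot\|$ be the maximum of the moduli of the coefficients on ${\mathcal S}$. Choose $\eta>0$ so that $|\nabla(p+h)|$ is bounded below on the support of $\zeta$ for all $h\in{\mathcal S}$ with $\|h\|\leq\eta$. The set
\[ {\mathcal K}:=\{h\in{\mathcal S}:\eta\leq\|h\|\leq2\eta\} \]
is compact. By proposition \ref{gap} and theorem \ref{genthm}, for each $h\in{\mathcal K}$ the phase $p+h$ has stable decay of order $|w|$ at every point. Covering the support of $\chi$, and then ${\mathcal K}$, by finitely many neighborhoods, one obtains $N$ and $\epsilon_1>0$ such that
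\begin{equation}
\left|\int e^{i\mu(p+h+R')}\chi a\,dx\right|\lesssim\mu^{-|w|}\|a\|_{C^N(B_1)} \label{core}
\end{equation}
for all $\mu>0$, $h\in{\mathcal K}$, and $\|R'\|_{C^N(B_1)}\leq\epsilon_1$. Fix an integer $L>|w|$. Increase $N$, if necessary, so that it exceeds $L$ and $1/\min w_i$, and only then choose how close $\Psi$ is to $p$. By \eqref{rescale}, this choice can ensure that $\|g\|<\eta$ and that all the $R_r$, $r\leq1$, are as small in $C^N(B_1)$ as is required below.

Let $r_0$ be the largest $r\in\{1,\frac12,\frac14,\ldots\}$ for which $\lambda r\leq1$ or $\|g_r\|\geq\eta$. Decomposing $\chi$ dyadically and rescaling gives
\begin{align*}
\int e^{i\lambda\Psi}\psi\,dx={}&r_0^{|w|}\int e^{i\lambda r_0(p+g_{r_0}+R_{r_0})}\chi\cdot(\psi\circ\delta_{r_0})\,dx\\
&+\sum_{r_0<r\leq1}r^{|w|}\int e^{i\lambda r(p+g_r+R_r)}\zeta\cdot(\psi\circ\delta_r)\,dx,
\end{align*}
where the sum is over dyadic $r$. In each term of the sum, $\lambda r>1$ and $\|g_r\|<\eta$, so the gradient of the phase is bounded below. Integrating by parts $L$ times bounds the sum by a constant times $\sum_{r>1/\lambda}r^{|w|}(\lambda r)^{-L}\lesssim\lambda^{-|w|}$. If $\lambda r_0\leq1$, the first term is trivially $O(\lambda^{-|w|})$. Otherwise $g_{r_0}\in{\mathcal K}$, because $\|g_{r/2}\|\leq2\|g_r\|$ for every $r$. Then \eqref{core} bounds the first term by a constant times $r_0^{|w|}(\lambda r_0)^{-|w|}=\lambda^{-|w|}$. This proves stable decay.

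For \eqref{lower}, choose a Schwartz function $\phi$ with compactly supported Fourier transform and $\int e^{ip}\phi\neq0$. This is possible because such functions are dense in the Schwartz class. Fourier inversion and rescaling give
\[ \frac{\lambda^{|w|}}{(2\pi)^n}\int\widehat\phi(\theta)\,I(\lambda,\lambda^{-1}\delta_\lambda\theta)\,d\theta=\int e^{i\Phi_{1/\lambda}(x)}\psi(\delta_{1/\lambda}x)\phi(x)\,dx. \]
By dominated convergence the right-hand side tends to $\psi(0)\int e^{ip}\phi\neq0$. Since $\lambda^{-1}\delta_\lambda\theta\to0$ uniformly on the support of $\widehat\phi$, \eqref{lower} follows, and theorem \ref{sharpthm} is proved.

\begin{proof}[Proof of corollary \ref{disp}]
Take $w_i=1/m$. By scaling and conjugation, it suffices to bound the Fourier transform of $e^{i(p+g)}$ uniformly over real polynomials $g$ of degree less than $m$. Fix a cutoff $\chi$ equal to one near the origin and supported in the neighborhood given by theorem \ref{sharpthm}. For $h(x):=g(x)-\xi\cdot x$,
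\[ \int e^{i(p+h)}\chi(\delta_{1/\lambda}x)\,dx=\lambda^{n/m}\int e^{i\lambda(p+h_\lambda)}\chi\,dx. \]
As $\lambda\to\infty$, $h_\lambda\to0$ locally uniformly in $\xi$. So on any bounded set of $\xi$ the right-hand side is eventually bounded by a constant depending only on $p$. The left-hand side converges, as a distribution in $\xi$, to the Fourier transform of $e^{i(p+g)}$.
\end{proof}

\section{Proof of theorem 1}\label{cubicsec}
Take $x_0=0$ and choose linear coordinates $(y,z)$ with $y\in V^\perp$ and $z\in V$. Give the coordinates of $y$ weight $\frac12$ and those of $z$ weight $\frac13$. The part of weight one of $\Phi(x)-\Phi(0)-\nabla\Phi(0)\cdot x$ is the sum of a nondegenerate quadratic form in $y$ and a nonsingular cubic form in $z$, and is therefore nonsingular. All remaining monomials have weight at least $\frac76$. Theorem \ref{sharpthm} applies with $|w|=\frac{n-k}2+\frac k3$. It gives the optimality of the exponent, and it gives the desired bound when $|\xi+\nabla\Phi(0)|$ is at most some $\epsilon_0>0$. If $U$ and $\epsilon$ are decreased sufficiently, then for all other $\xi$ one has $|\nabla\Psi+\xi|\geq c(1+|\xi|)$ on $U$, and integration by parts finishes the proof.

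The last proposition shows that, for smooth phases, the hypothesis of theorem \ref{cubicthm} is weaker than that of \cite[Theorem 1]{gressman}. The first example in the introduction shows that it is strictly weaker. Since $\dim\ker H_x\leq\dim V_{M,x}$, the exponent obtained here is never worse.
\begin{proposition}\label{compare}
If a smooth phase $\Phi$ satisfies \eqref{gcond} on an open set $\Omega$, then it satisfies the hypothesis of theorem \ref{cubicthm} at every $x_0\in\Omega$.
\end{proposition}
\begin{proof}
Let $T$ be the symmetric trilinear form of third derivatives at $x_0$. Suppose that the cubic form on $V=\ker H_{x_0}$ has a nonzero complex critical point $a+ib$, with $a,b\in V$. After multiplication by a complex scalar, $|b|=1$. For all $v'\in V$,
\begin{equation}
T(a,a,v')=T(b,b,v'),\qquad T(a,b,v')=0. \label{sing}
\end{equation}
Write $H(t)$ for the Hessian at $x_0+ta$, so that $H(t)=H(0)+tT(a,\cdot,\cdot)+O(t^2)$. By \eqref{sing}, the vector $T(a,b,\cdot)$ is orthogonal to $V$, and hence equals $H(0)b'$ for some $b'$. It follows that $H(t)(b-tb')=O(t^2)$. With $\mu:=t^{3/2}$, the component of $b-tb'$ orthogonal to $V_{\mu,x_0+ta}$ is therefore $O(t^{1/2})$. So there are unit vectors $v_t\in V_{\mu,x_0+ta}$ tending to $b$ as $t\to0^+$.

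Condition \eqref{gcond} provides unit vectors $v_t'$ with $|H(t)v_t'|\leq Rt^{3/2}$ and $T(v_t,v_t,v_t')\geq K'$. Along a sequence they converge to some $v'\in V$ with $T(b,b,v')\geq K'$. On the other hand, since $H(0)a=0$,
\[ T(a,a,v')=\lim t^{-1}\,v_t'\cdot H(t)a=\lim t^{-1}\,a\cdot H(t)v_t'=0. \]
This contradicts \eqref{sing}.
\end{proof}

\end{document}
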